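# Sharp Zone and Minimum Inequalities for Complex Gaussian Vectors

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study how much of a complex sphere can be covered by neighborhoods of hyperplanes and algebraic hypersurfaces. For homogeneous hypersurfaces of degrees $k_j$ in $\mathbb C^d$ and neighborhoods of radii $t_j$, the uncovered fraction is at least $(1-\sum_jk_jt_j^2)_+^{d-1}$. The hypersurfaces may be singular, and the radii may be large and unequal. The bound is sharp and gives a volumetric form of the complex plank theorem. We also compare dependent and independent complex Gaussian blocks. The number of blocks that fall in given monotone sets is smallest in convex order under independence. These results solve the Gaussian minimum problem over the complex field and prove the complex form of the Mallat–Zeitouni conjecture with constant one. They also give sharp distributional bounds for condition numbers. The proofs compute the dimension of one space of polynomials in two systems of coordinates. The corresponding real problems are not settled here.

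## 1 Introduction

Independence is the extreme case in many inequalities for Gaussian vectors. For given variances, it makes the largest absolute coordinate stochastically largest (Khatri, 1967; Šidák, 1967). We ask which dependence makes the smallest absolute coordinate smallest. We distinguish a Gaussian problem, which concerns the distribution of this minimum, from a geometric problem, which concerns the part of a sphere covered by neighborhoods of hyperplanes. Such neighborhoods are called zones. Our main question is whether these problems have exact answers over the complex field.

For real vectors, Šidák (1971) shows that independence does not minimize the probability that all coordinates are large. Gordon et al. (2005) compare dependent and independent minima up to constants. Litvak (2018) proposes the regular simplex as the extreme correlation structure. Kunisky (2026) disproves this proposal, suggests equally spaced directions in a plane, and reduces the new conjecture to a volumetric extension of the zone theorem of Jiang and Polyanskii (2017). A related conjecture of Mallat and Zeitouni (2011) concerns the sum of the $k$ smallest squared coordinates. It states that the Karhunen–Loève basis minimizes the expectation of this sum. Litvak and Tikhomirov (2018) prove it up to an absolute constant.

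In complex space, Ball (2001) proves that open zones of radii $t_j$ leave a point of the sphere uncovered when $\sum_jt_j^2\le1$. Glazyrin et al. (2023, 2024) extend this theorem to hypersurfaces and to the ball. These results provide one uncovered point. Gray (1985) gives the exact volume of a tube around a smooth projective hypersurface when the radius is small enough. Demmel (1988) and Bürgisser et al. (2006) bound tube volumes without smoothness, but their bounds are not sharp.

We obtain a sharp lower bound for the uncovered volume, with no condition on smoothness, position, or radii. It agrees with Gray's formula for small radii and stays positive until the threshold of the plank theorem is reached. It implies that independence makes the minimum modulus of a complex Gaussian vector stochastically smallest, for every dimension and every list of variances.

We then consider the number of small coordinates. Any dependence increases this count in convex order. The result allows coordinates to be replaced by positive semidefinite Hermitian forms. It contains both orthant inequalities and gives the optimality of the Karhunen–Loève basis for every $k$.

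The proofs use subspaces of homogeneous polynomials. The reproducing kernel of a subspace integrates to its dimension and is small near points where its elements vanish to high order. Both facts are standard in the theory of partial Bergman kernels (Berman, 2007; Ross and Singer, 2017). The link between these kernels and multinomial probabilities is also known (Zelditch, 2009). We use the further fact that dimensions are unchanged by an invertible linear map, even if it is not unitary. Vector-valued polynomials allow us to treat counts as well as unions.

Our contribution is a solution of the complex forms of the minimum problem and the Mallat–Zeitouni problem, together with a volumetric complex plank theorem. The two problems were originally posed for real vectors, and we know of no earlier solution of their complex forms. Section 5.3 explains why our comparison does not extend to the real case.

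Proofs of the counting inequality and the three theorems are given in the supplement.

## 2 Uncovered sets and polynomial spaces

We describe an uncovered set through polynomials that are small on the covered set. The dimension of the resulting space bounds the uncovered measure from below.

### 2.1 Notation

Write $\langle z,v\rangle=\sum_az_a\bar v_a$ and $|z|^2=\langle z,z\rangle$. Let $\mathbb S$ be the unit sphere of $\mathbb C^d$, with uniform probability measure $\sigma$. Distances are Euclidean, and $Z(P)$ denotes the zero set in $\mathbb C^d$ of a polynomial $P$. For $z\in\mathbb C^m$, define
$$
u(z)=(|z_1|^2,\ldots,|z_m|^2).
$$
Under $\sigma$, the vector $u(x)$ is uniform on the simplex $\{u\ge0:\sum_au_a=1\}$.

A standard complex Gaussian vector $G$ has density $\pi^{-d}e^{-|z|^2}$. Throughout, a complex Gaussian vector is a complex linear image of such a vector. It is therefore centered and circularly symmetric. Its covariance may be singular.

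### 2.2 Homogeneous polynomials and the normalized kernel

Let $H_N$ be the space of homogeneous polynomials of degree $N$ on $\mathbb C^d$, with the inner product of $L^2(\sigma)$. Its dimension is
$$
D_N=\binom{N+d-1}{d-1}.
$$
Distinct monomials are orthogonal, and $\int|x^\beta|^2d\sigma=\beta!\,(d-1)!/(N+d-1)!$ for $|\beta|=N$. Thus
$$
e_\beta(z)=\left(D_N\frac{N!}{\beta!}\right)^{1/2}z^\beta,\qquad|\beta|=N,
$$
is an orthonormal basis. For $x\in\mathbb S$, define $\kappa_x=D_N^{-1/2}\sum_\beta\overline{e_\beta(x)}\,e_\beta$. Then
$$
f(x)=D_N^{1/2}\langle f,\kappa_x\rangle\quad(f\in H_N),\qquad\|\kappa_x\|=1.\tag{1}
$$
The first identity shows that $\kappa_x$ does not depend on the choice of unitary coordinates.

Let $\Pi_I$ denote orthogonal projection onto a subspace $I$. If $I$ is spanned by the monomials with exponents in a set $\mathcal B$, then
$$
\|\Pi_I\kappa_x\|^2=\sum_{\beta\in\mathcal B}\frac{N!}{\beta!}u(x)^\beta=\Pr(M\in\mathcal B),\tag{2}
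$$
where $M$ is multinomial with $N$ trials and cell probabilities $u(x)$. The law of large numbers therefore identifies points at which this projection is small.

### 2.3 The counting inequality

Fix vectors $a_1,\ldots,a_n\in\mathbb C^k$. For $J\subset\{1,\ldots,n\}$, let
$$
r(J)=\dim\operatorname{span}\{a_j:j\in J\}.
$$
We identify $H_N\otimes\mathbb C^k$ with the $\mathbb C^k$-valued homogeneous polynomials of degree $N$. Given subspaces $I_{j,N}\subset H_N$, define
$$
W_N=\{F\in H_N\otimes\mathbb C^k:\langle F(\cdot),a_j\rangle\in I_{j,N}\text{ for every }j\}.\tag{3}
$$

**Proposition 2.1.** *Let $A_1,\ldots,A_n$ be Borel subsets of $\mathbb S$. Suppose that, for each $j$, $\|\Pi_{I_{j,N}}\kappa_x\|\to0$ as $N\to\infty$ for almost every $x\in A_j$. Then*
$$
\limsup_{N\to\infty}\frac{\dim W_N}{D_N}\le\int_{\mathbb S}\bigl[k-r(\{j:x\in A_j\})\bigr]\,d\sigma(x).\tag{4}
$$

When $k=1$ and every $a_j=1$, the space $W_N$ is the intersection of the $I_{j,N}$. The right side of (4) is then the measure of the set left uncovered by the $A_j$. Section S1 proves the proposition.

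## 3 Main results

We apply Proposition 2.1 to two kinds of subspaces. Multiples of a fixed polynomial give bounds for tubes. Spans of monomials give comparisons with independent blocks.

### 3.1 Volume outside tubes

**Theorem 3.1.** *Let $d\ge2$, and let $P_1,\ldots,P_n$ be nonzero homogeneous polynomials on $\mathbb C^d$ of degrees $k_j\ge1$. For any $t_1,\ldots,t_n>0$,*
$$
\sigma\{x\in\mathbb S:\operatorname{dist}(x,Z(P_j))\ge t_j\text{ for every }j\}\ge\Bigl(1-\sum_{j=1}^nk_jt_j^2\Bigr)_+^{d-1}.\tag{5}
$$

A multiple of $P_j^m$ vanishes to order at least $m$ at every point of $Z(P_j)$. By (2), an order of about $Nt_j^2$ makes it small throughout the tube of radius $t_j$. Imposing all these conditions uses about $N\sum_jk_jt_j^2$ of the available degree. The dimension of the space of remaining factors gives the right side of (5). Section S2.1 gives the details.

For unit vectors $v_j$, the theorem reads
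$$
\sigma\{x:|\langle x,v_j\rangle|\ge t_j\text{ for every }j\}\ge\Bigl(1-\sum_jt_j^2\Bigr)_+^{d-1}.\tag{6}
$$
Equality holds for orthonormal $v_j$, because $u(x)$ is uniform on the simplex. Thus orthogonal zones cover the largest area whenever $n\le d$, for all radii. For $n>d$, the bound remains valid but need not be attained.

The next result removes homogeneity. Let $B_\rho$ be the closed centered ball of radius $\rho$ in $\mathbb C^d$.

**Theorem 3.2.** *Let $d\ge1$, let $P_1,\ldots,P_n$ be polynomials on $\mathbb C^d$ of degrees $k_j\ge1$, and let $t_j>0$. Define*
$$
U=\{z:\operatorname{dist}(z,Z(P_j))\ge t_j\text{ for every }j\},\qquad s=\sum_jk_jt_j^2.
$$
*Then, for every $\rho>0$,*
$$
\operatorname{vol}(U\cap B_\rho)\ge\frac{\pi^d}{d!}(\rho^2-s)_+^d,\qquad\Pr(G\in U)\ge e^{-s}.\tag{7}
$$

Both bounds are attained by distinct coordinate hyperplanes. Section S2.2 derives them from Theorem 3.1.

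### 3.2 Comparison with independent blocks

A set $K\subset[0,\infty)^m$ is a lower set if $u\in K$ and $0\le u'\le u$, coordinate by coordinate, imply $u'\in K$. It need not be convex.

**Theorem 3.3.** *Let $(Z_1,\ldots,Z_n)$ be a complex Gaussian vector whose block $Z_j$ is standard in $\mathbb C^{d_j}$. Let $Z_1^0,\ldots,Z_n^0$ be independent with the same marginal distributions. For Borel lower sets $K_j\subset[0,\infty)^{d_j}$, define*
$$
J=\{j:u(Z_j)\in K_j\},\qquad J^0=\{j:u(Z_j^0)\in K_j\}.
$$
*For the rank function $r$ of any vectors $a_1,\ldots,a_n\in\mathbb C^k$,*
$$
E\,r(J)\le E\,r(J^0).\tag{8}
$$
*Moreover, for every convex function $\varphi$ on $[0,n]$,*
$$
E\,\varphi(|J|)\ge E\,\varphi(|J^0|).\tag{9}
$$

No restriction is placed on the covariances between blocks. When the joint covariance is nonsingular, the blocks form a system of linear coordinates. In these coordinates, the conditions in (3) act on each monomial separately. The dimension of $W_N$ is therefore the same as under independence. Section S3 gives the proof, which establishes the comparison on each sphere before integrating over the radius.

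## 4 Gaussian minima and approximation

### 4.1 The minimum and Hermitian forms

**Corollary 4.1.** *Let $Y$ be a complex Gaussian vector, and let $Q_j=Y^*A_jY$ for positive semidefinite Hermitian matrices $A_1,\ldots,A_n$. For all $c_j\ge0$,*
$$
\Pr(Q_j>c_j\text{ for every }j)\ge\prod_{j=1}^n\Pr(Q_j>c_j).\tag{10}
$$
*In particular, if $v_j=E|Y_j|^2>0$, then for all $t\ge0$ and $p>0$,*
$$
\Pr\Bigl(\min_j|Y_j|>t\Bigr)\ge\exp\Bigl(-t^2\sum_jv_j^{-1}\Bigr),\qquad
E\min_j|Y_j|^p\ge\Gamma\Bigl(1+\frac p2\Bigr)\Bigl(\sum_jv_j^{-1}\Bigr)^{-p/2}.\tag{11}
$$
*Independent coordinates attain both bounds in (11).*

*Proof.* Write $Y=MG$ and $M^*A_jM=V_j^*\Lambda_jV_j$, where $V_j$ is unitary and $\Lambda_j$ is diagonal with entries $\lambda_{ja}\ge0$. Apply Theorem 3.3 with $Z_j=V_jG$ and $K_j=\{u:\sum_a\lambda_{ja}u_a\le c_j\}$. The choice $\varphi(m)=(1-m)_+$ gives (10). Each $|Y_j|^2$ is exponential with mean $v_j$, which gives the first bound in (11). Integrating it against $pt^{p-1}dt$ gives the second. ∎

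The choice $\varphi(m)=(m-n+1)_+$ gives the corresponding inequality for the events $\{Q_j\le c_j\}$. That inequality also follows from the Gaussian correlation theorem of Royen (2014), as does (10) for two forms. For three or more forms, the two orthant inequalities are no longer equivalent.

### 4.2 Optimality of the Karhunen–Loève basis

Suppose that a random vector in $\mathbb C^n$ is expanded in an orthonormal basis and its $n-k$ largest coefficients are retained. If $Y$ is the coefficient vector, the squared error is $L_k\{u(Y)\}$, where $L_k(u)$ is the sum of the $k$ smallest entries of $u$. The Karhunen–Loève basis consists of eigenvectors of the covariance matrix.

**Corollary 4.2.** *Let $Y$ be a complex Gaussian vector in $\mathbb C^n$ whose covariance has eigenvalues $\lambda_1,\ldots,\lambda_n$. Let $X$ have independent complex Gaussian coordinates with these variances. For every $1\le k\le n$,*
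$$
E\,L_k\{u(X)\}\le E\,L_k\{u(Y)\}.
$$
*Hence the Karhunen–Loève basis minimizes the expected squared error over all orthonormal bases.*

*Proof.* By continuity, we may assume that $v_j=E|Y_j|^2>0$ for every $j$. For $u\ge0$,
$$
L_k(u)=\int_0^\infty\bigl(k-\#\{j:u_j\le t\}\bigr)_+\,dt.
$$
Let $\xi_1,\ldots,\xi_n$ be independent standard exponential variables, and define
$$
g(w)=E\,L_k(w_1\xi_1,\ldots,w_n\xi_n).
$$
Apply (9) with $Z_j=Y_j/\sqrt{v_j}$, $K_j=[0,t/v_j]$, and $\varphi(m)=(k-m)_+$. Integration over $t$ gives $E\,L_k\{u(Y)\}\ge g(v)$.

The remaining step is the majorization argument of Marshall and Proschan (1965). The function $L_k$ is a minimum of linear functions, so $g$ is concave. It is also symmetric. The diagonal $v$ of the covariance is the image of $\lambda$ under a doubly stochastic matrix. It is therefore a convex combination of permutations of $\lambda$. Hence $g(v)\ge g(\lambda)=E\,L_k\{u(X)\}$. ∎

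## 5 Geometric consequences and scope

### 5.1 Condition numbers

Suppose that the ill-posed inputs of a numerical problem lie in $Z(P)$, where $P$ is homogeneous of degree $k$. The associated conic condition number is at most
$$
\mathcal C(z)=\frac{|z|}{\operatorname{dist}(z,Z(P))}.
$$
Theorem 3.1 gives
$$
\Pr\{\mathcal C(G)>1/t\}\le1-(1-kt^2)_+^{d-1}\qquad(t>0).\tag{12}
$$
For the determinant of an $m\times m$ matrix, $k=m$ and $d=m^2$. The distribution computed by Edelman (1992) shows that (12) is then an equality for every $t$. Matrix inversion therefore has the stochastically largest condition number among problems with this degree and dimension. Gray's formula gives equality for every smooth projective hypersurface when $t$ is small.

Theorem 3.2 also applies to a random perturbation of a fixed input. For any polynomial $P$ of degree $k\ge1$, any $z_0\in\mathbb C^d$, and $\tau>0$,
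$$
\Pr\{\operatorname{dist}(z_0+\tau G,Z(P))<t\}\le1-e^{-kt^2/\tau^2}.
$$
This follows by applying (7) to $P(z_0+\tau z)$. The bound depends on neither the dimension nor $z_0$.

### 5.2 Partial covering by cylinders

**Corollary 5.1.** *Let $v_j\in\mathbb C^d$ be unit vectors, let $\Omega_j\subset\mathbb C$ be Borel sets, and let $C_j=\{z:\langle z,v_j\rangle\in\Omega_j\}$. Then*
$$
\operatorname{vol}\Bigl(B_\rho\setminus\bigcup_{j=1}^nC_j\Bigr)\ge\frac1{d!}\Bigl(\pi\rho^2-\sum_{j=1}^n\operatorname{area}\Omega_j\Bigr)_+^d.
$$

*Proof.* Given $\varepsilon>0$, cover each $\Omega_j$ by countably many open discs with total area at most $\operatorname{area}\Omega_j+\varepsilon$. The cylinder over a disc of radius $t$ is the tube of radius $t$ around an affine hyperplane. Apply (7) to finitely many of these tubes, let their number increase, and then let $\varepsilon\to0$. ∎

### 5.3 The real case

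Inequality (10) is false for real Gaussian vectors. Let $X_1,X_2,X_3$ be the projections of a standard Gaussian vector $X\in\mathbb R^2$ on three lines at mutual angles of 60 degrees. Then $\min_j|X_j|\le|X|/2$, so
$$
\Pr\Bigl(\min_j|X_j|>t\Bigr)\le e^{-2t^2}.
$$
Under independence, this probability is $e^{-3t^2/2+o(t^2)}$, which is larger for large $t$. The real and complex minimum problems thus have different extreme cases. Our results do not prove the conjectures of Kunisky (2026), and we make no claim about the real form of Corollary 4.2.

## 6 Conclusion

This paper has bounded the volume outside tubes around complex hypersurfaces in terms of their degrees and radii alone. The bound holds on spheres, in balls, and under Gaussian measure, and it is sharp in each setting. The same dimension count shows that dependence between complex Gaussian blocks increases monotone counts in convex order. Independence is therefore the extreme case for the minimum modulus, and the Karhunen–Loève basis is optimal when the largest coefficients are retained.

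Inequality (8) covers submodular set functions that are ranks of complex vector configurations. A natural extension is to ask whether it holds for every submodular function. This would require an argument for set functions that have no linear representation.

# Supplementary material

Section S1 proves the counting inequality, Section S2 proves the tube bounds, and Section S3 proves the comparison with independent blocks.

## S1 Proof of the counting inequality

*Proof of Proposition 2.1.* Let $F_1,\ldots,F_L$ be an orthonormal basis of $W_N$, where $L=\dim W_N$. Define
$$
h_N(x)=\frac1{D_N}\sum_{i=1}^L|F_i(x)|^2,\qquad\text{so that}\qquad\int h_N\,d\sigma=\frac{\dim W_N}{D_N}.\tag{S1.1}
$$
By (1), for every $F\in H_N\otimes\mathbb C^k$ and $b\in\mathbb C^k$,
$$
\langle F,\kappa_x\otimes b\rangle=D_N^{-1/2}\langle F(x),b\rangle.
$$
Consequently, for any orthonormal basis $b_1,\ldots,b_k$ of $\mathbb C^k$,
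$$
h_N(x)=\sum_{l=1}^k\|\Pi_{W_N}(\kappa_x\otimes b_l)\|^2.\tag{S1.2}
$$
Each term is at most one, so $0\le h_N\le k$.

Let $F\in W_N$ have norm one. The scalar polynomial $f=\langle F(\cdot),a_j\rangle$ belongs to $I_{j,N}$ and has norm at most $|a_j|$. Hence
$$
|\langle F,\kappa_x\otimes a_j\rangle|=|\langle f,\kappa_x\rangle|\le|a_j|\,\|\Pi_{I_{j,N}}\kappa_x\|.
$$
Taking the supremum over $F$ gives
$$
\|\Pi_{W_N}(\kappa_x\otimes a_j)\|\le|a_j|\,\|\Pi_{I_{j,N}}\kappa_x\|.\tag{S1.3}
$$

Fix $x$ outside the null sets in the hypothesis, and let $J(x)=\{j:x\in A_j\}$. The right side of (S1.3) tends to zero for every $j\in J(x)$. By linearity, $\|\Pi_{W_N}(\kappa_x\otimes b)\|\to0$ for every $b$ in the span of $\{a_j:j\in J(x)\}$. Choose the basis in (S1.2), independently of $N$, so that its first $r(J(x))$ vectors lie in this span. It follows that
$$
\limsup_{N\to\infty}h_N(x)\le k-r(J(x)).
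$$
Fatou's lemma applied to $k-h_N$, together with (S1.1), gives (4). ∎

## S2 Proofs of the tube bounds

### S2.1 The sphere

*Proof of Theorem 3.1.* Let $s=\sum_jk_jt_j^2$. We may assume that $s<1$, so that every $t_j<1$. Set $m_j=\lceil Nt_j^2\rceil$, and take $N$ large enough that $\sum_jk_jm_j\le N$. Define
$$
I_{j,N}=P_j^{m_j}H_{N-k_jm_j},\qquad A_j=\{x\in\mathbb S:\operatorname{dist}(x,Z(P_j))<t_j\}.
$$

We first verify the hypothesis of Proposition 2.1. Fix $x\in A_j$, and choose $w\in Z(P_j)$ with $|x-w|<t_j$. Since $t_j<1$, the point $w$ is nonzero. Choose unitary coordinates in which $w$ lies on the first axis. Then
$$
p:=\sum_{a=2}^d|x_a|^2\le|x-w|^2<t_j^2.
$$
Because $P_j(w)=0$, the coefficient of $z_1^{k_j}$ in $P_j$ is zero. Every monomial of $P_j$ therefore has degree at least one in $z_2,\ldots,z_d$. Thus $I_{j,N}$ is contained in the span of the monomials with $\beta_2+\cdots+\beta_d\ge m_j$. Equation (2) and the law of large numbers give
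$$
\|\Pi_{I_{j,N}}\kappa_x\|^2\le\Pr\{\operatorname{Bin}(N,p)\ge Nt_j^2\}\longrightarrow0.
$$

Now take $k=1$ and every $a_j=1$ in (3). The space $W_N=\bigcap_jI_{j,N}$ contains
$$
\Bigl(\prod_jP_j^{m_j}\Bigr)H_{N'},\qquad N'=N-\sum_jk_jm_j.
$$
Multiplication by a nonzero polynomial is injective, so $\dim W_N\ge D_{N'}$. Since $N'/N\to1-s$,
$$
\frac{D_{N'}}{D_N}\longrightarrow(1-s)^{d-1}.
$$
Proposition 2.1 now gives (5). ∎

### S2.2 The ball and Gaussian measure

*Proof of Theorem 3.2.* Fix $\rho>0$ and $0<\varepsilon<1/\rho$. Write points of $\mathbb C^{d+1}$ as $x=(x_0,x')$. Define
$$
\widetilde P_0(x)=x_0,\qquad\widetilde P_j(x)=x_0^{k_j}P_j\Bigl(\frac{x'}{\varepsilon x_0}\Bigr),\quad j=1,\ldots,n.
$$
These are nonzero homogeneous polynomials of degrees $1,k_1,\ldots,k_n$. Give their zero sets the radii
$$
\widetilde t_0=(1-\varepsilon^2\rho^2)^{1/2},\qquad\widetilde t_j=\varepsilon(t_j+\eta_j),\qquad\eta_j=\varepsilon^2\rho^2(\rho+t_j).
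$$
Let $\widetilde U$ be the uncovered part of the unit sphere of $\mathbb C^{d+1}$. Theorem 3.1 gives
$$
\sigma(\widetilde U)\ge\varepsilon^{2d}\Bigl(\rho^2-\sum_{j=1}^nk_j(t_j+\eta_j)^2\Bigr)_+^d.\tag{S2.1}
$$

For $|z|<1/\varepsilon$, let
$$
x(z)=(x_0,\varepsilon z),\qquad x_0=(1-\varepsilon^2|z|^2)^{1/2}.
$$
Suppose that $x(z)\in\widetilde U$. The condition for $\widetilde P_0$ is $x_0\ge\widetilde t_0$, so $|z|\le\rho$. We claim that $z\in U$. Otherwise, there are $j$ and $w\in Z(P_j)$ with $|z-w|<t_j$. The point $(x_0,\varepsilon x_0w)$ is a zero of $\widetilde P_j$. Since $1-x_0\le\varepsilon^2\rho^2$ and $|w|\le\rho+t_j$, its distance from $x(z)$ is
$$
\varepsilon|z-x_0w|\le\varepsilon\{|z-w|+(1-x_0)|w|\}<\widetilde t_j.
$$
This contradicts $x(z)\in\widetilde U$ and proves the claim.

For a uniform point $x$ on the sphere of $\mathbb C^{d+1}$, the vector $x'$ is uniform in the unit ball of $\mathbb C^d$ and is independent of the phase of $x_0$. Hence $(\bar x_0/|x_0|)x'$ is also uniform in that ball. The set $\widetilde U$ is invariant under multiplication by a complex number of modulus one. Therefore,
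$$
\sigma(\widetilde U)=\frac{d!}{\pi^d}\,\varepsilon^{2d}\operatorname{vol}\{z:x(z)\in\widetilde U\}\le\frac{d!}{\pi^d}\,\varepsilon^{2d}\operatorname{vol}(U\cap B_\rho).
$$
Combining this with (S2.1) and letting $\varepsilon\to0$ gives the first bound in (7).

For the second bound, write $e^{-|z|^2}=\int_{|z|^2}^\infty e^{-y}dy$. Then
$$
\Pr(G\in U)=\pi^{-d}\int_0^\infty e^{-y}\operatorname{vol}(U\cap B_{\sqrt y})\,dy\ge\int_s^\infty e^{-y}\frac{(y-s)^d}{d!}\,dy=e^{-s}.\qquad∎
$$

## S3 Proof of the comparison with independent blocks

Theorem 3.3 is immediate for $n=1$, so assume that $n\ge2$. Let $d=\sum_jd_j$, and note that $d_j<d$ for every $j$. For a vector $y$ of length $d$, write $y^{(j)}$ for its $j$th block, of length $d_j$.

The boundary of a lower set $K$ has Lebesgue measure zero. Indeed, if $u$ has positive entries and $u+c\mathbf 1$ lies in the closure of $K$ for some $c>0$, then $u$ is interior to $K$. Each line parallel to $\mathbf 1$ thus meets the boundary in at most one point of the open orthant, and Fubini's theorem applies.

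Let $V_j$ be a $d_j\times d$ matrix with orthonormal rows. Under $\sigma$, the vector $u(V_jx)$ has the law of $d_j$ coordinates of a uniform point in the simplex. This law is absolutely continuous because $d_j<d$. Hence, for every lower set $K_j$,
$$
\sigma\{x:u(V_jx)\in\partial K_j\}=0.\tag{S3.1}
$$

### S3.1 Comparison on the sphere

**Lemma S3.1.** *Let each $V_j$ be a $d_j\times d$ matrix with orthonormal rows, and let each $K_j$ be a Borel lower set. Then*
$$
\int r(\{j:u(V_jx)\in K_j\})\,d\sigma(x)\le\int r(\{j:u(x^{(j)})\in K_j\})\,d\sigma(x).\tag{S3.2}
$$

*Proof.* Let $V$ be the $d\times d$ matrix obtained by stacking the $V_j$. Suppose first that $V$ is invertible. Define
$$
I_{j,N}=\sum_{\substack{\alpha\in\mathbb Z_{\ge0}^{d_j},\ |\alpha|\le N\\ \alpha/N\notin K_j}}(V_jz)^\alpha H_{N-|\alpha|},\qquad A_j=\{x\in\mathbb S:u(V_jx)\in K_j\}.
$$
The complement of $K_j$ is closed under increasing coordinates. This gives the following description in any linear coordinate system that includes the entries of $V_jz$. The space $I_{j,N}$ is spanned by the monomials of degree $N$ whose exponent vector $\alpha$ in these entries satisfies $\alpha/N\notin K_j$. We use this description twice.

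First, complete the rows of $V_j$ to a unitary matrix. Equation (2) gives
$$
\|\Pi_{I_{j,N}}\kappa_x\|^2=\Pr(M'/N\notin K_j),
$$
where $M'$ consists of the $d_j$ multinomial counts with cell probabilities $u(V_jx)$. This probability tends to zero whenever $u(V_jx)$ is interior to $K_j$. By (S3.1), the hypothesis of Proposition 2.1 holds.

Second, use the coordinates $y=Vz$, which include all the blocks at once. Write
$$
F=\sum_{|\beta|=N}y^\beta c_\beta,\qquad c_\beta\in\mathbb C^k.
$$
Then $F\in W_N$ if and only if $\langle c_\beta,a_j\rangle=0$ whenever $\beta^{(j)}/N\in K_j$. These conditions concern each coefficient $c_\beta$ separately. Hence
$$
\frac{\dim W_N}{D_N}=\frac1{D_N}\sum_{|\beta|=N}\bigl[k-r(\{j:\beta^{(j)}/N\in K_j\})\bigr].\tag{S3.3}
$$
The right side does not depend on $V$.

The uniform distribution on the $D_N$ points $\beta/N$ converges weakly to the uniform distribution on the simplex, which is the law of $u(x)$. The summand in (S3.3) is a bounded function of $\beta/N$. By (S3.1), applied to the coordinate projections, this function is continuous almost everywhere for the limiting law. Thus
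$$
\lim_{N\to\infty}\frac{\dim W_N}{D_N}=k-\int r(\{j:u(x^{(j)})\in K_j\})\,d\sigma(x).
$$
Proposition 2.1 gives (S3.2).

If $V$ is singular, approximate it by invertible matrices and apply the Gram–Schmidt procedure to the rows within each block. The resulting matrices are invertible, have orthonormal rows within each block, and converge to $V$. By (S3.1), the corresponding indicators converge almost everywhere. Dominated convergence gives (S3.2) for $V$. ∎

### S3.2 Gaussian blocks and convex order

*Proof of Theorem 3.3.* Let $\Sigma$ be the joint covariance, and set $V=\Sigma^{1/2}$. The diagonal blocks of $\Sigma$ are identity matrices, so each row block $V_j$ has orthonormal rows. We may take $Z_j=V_jG$ and $Z_j^0=G^{(j)}$.

Write $G=Rx$, where $x$ has law $\sigma$ and is independent of $R=|G|$. Conditional on $R$, apply Lemma S3.1 to the lower sets $R^{-2}K_j$. Integration over $R$ gives (8).

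For $1\le k\le n$, take $a_j=(1,j,\ldots,j^{k-1})$. Any $k$ of these vectors are linearly independent, by the Vandermonde determinant. Hence $r(J)=\min(k,|J|)$, and (8) becomes
$$
E(k-|J|)_+\ge E(k-|J^0|)_+.\tag{S3.4}
$$
On the integers $0,\ldots,n$, a convex function has the form
$$
\varphi(m)=b_0+b_1m+\sum_{k=1}^{n-1}c_k(k-m)_+,\qquad c_k=\varphi(k-1)-2\varphi(k)+\varphi(k+1)\ge0.
$$
The blocks have the same marginal distributions in the two models, so $E|J|=E|J^0|$. Multiplying (S3.4) by $c_k$ and summing gives (9). ∎
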